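\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\title{Almost all Bianchi modular forms are base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\D{\mathbb D}
\renewcommand\O{\mathcal O}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cQ{\mathcal Q}
\newcommand\cT{\mathcal T}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\cZ{\mathcal Z}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
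\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Fil}{Fil}

\begin{document}\maketitle

\begin{abstract}
Let $K$ be any imaginary quadratic field. We prove that, at every fixed level, almost all cuspidal Bianchi eigenforms over $K$, ordered by weight, are twists of base changes from $\Q$. This gives an asymptotic formula for the dimension of $H^1(\SL(2,\O_K),\Sym^n\otimes\overline{\Sym}{}^n)$ as $n\to\infty$ outside a set of density zero. Its main term is the lower bound of Finis, Grunewald and Tirao. Previously only the order of magnitude was known. The main step is a rigidity theorem for two $p$-adic families of local Galois representations which are simultaneously crystalline at many points.
\end{abstract}

\tableofcontents

\section{Introduction}

For an arithmetic lattice $\Gamma$ in a semisimple Lie group $G$, one would like to know how $H^*(\Gamma,E)$ grows with the finite-dimensional representation $E$ of $G$. If $G$ has a discrete series, the trace formula gives the answer. If it has none, the term proportional to $\dim E$ vanishes and the trace formula gives little more than an upper bound. The basic example is $G=\SL(2,\C)$. Here $\Gamma$ is a congruence subgroup of $\SL(2,\O_K)$ for an imaginary quadratic field $K$, and the modules which carry cuspidal cohomology are
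\[
E_n=\Sym^n\otimes\overline{\Sym}{}^n .
\]

Finis, Grunewald and Tirao \cite{FGT} computed the dimension of the subspace $H^1_{\rm bc}$ of $H^1_{\rm cusp}(\SL(2,\O_K),E_n)$ which comes from elliptic modular forms by base change and twisting. It grows linearly in $n$. In their computations for ten fields it was the whole cuspidal cohomology, with two exceptions. They asked whether, apart from CM classes, this holds for all large $n$. The computations in \cite{CM,RS} point the same way.

The theoretical work on this question has produced upper bounds. The bound $O(n^2/\log n)$ of \cite{FGT} was improved to $O(n^{5/3+\epsilon})$ by Marshall \cite{Ma}, to $O(n^{3/2+\epsilon})$ by Hu \cite{Hu}, and to $O(n)$ by Fu \cite{Fu}. Fu's theorem gives the correct order of magnitude. It leaves open whether the lifts account for most of the cohomology. We show that they do.

\subsection{Results}

Let $\cK$ be a compact open subgroup of $\GL(2,\mathbb A_{K,f})$. Let $\cA(n,\cK)$ be the set of cuspidal automorphic representations $\pi$ of $\GL(2,\mathbb A_K)$ with $\pi_f^{\cK}\ne0$ for which $\pi_\infty$ is unitarily induced from the characters $(z/|z|)^{\pm(n+1)}$. These representations make up the cuspidal cohomology with coefficients in $E_n$. Call $\pi$ \emph{genuine} if it is neither a twist of a base change from $\Q$ nor automorphically induced from a quadratic extension of $K$. Let $g(n)$ be the number of genuine elements of $\cA(n,\cK)$.

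\begin{theorem}\label{main}
For every $K$, every $\cK$ and every $\epsilon>0$, the set of $n$ with $g(n)>\epsilon n$ has density zero. Moreover $\sum_{n\le N}g(n)=o(N^2)$.
\end{theorem}

For the Bianchi groups themselves the main term is explicit. Let $\mathcal R$ be the set of primes ramified in $K$, and let $p^{\nu_p}$ be the exact power of $p$ dividing the discriminant. Put $c_2=2^{|\mathcal R|-4}$ if all odd $p\in\mathcal R$ are congruent to $1$ modulo $4$, and $c_2=0$ otherwise.

\begin{theorem}\label{formula}
For every imaginary quadratic field $K$ we have
\[
\dim H^1(\SL(2,\O_K),E_n)=\Bigl(\frac1{24}\prod_{p\in\mathcal R}(p^{\nu_p}+1)+c_2(-1)^{n+1}\Bigr)n+o(n)
\]
as $n\to\infty$ outside a set of density zero, and
\[
\sum_{n\le N}\dim H^1(\SL(2,\O_K),E_n)\sim\frac{N^2}{48}\prod_{p\in\mathcal R}(p^{\nu_p}+1).
\]
\end{theorem}

We do not remove the exceptional set of weights, and we obtain no rate of convergence. The finiteness question of \cite{FGT} is not settled here.

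Both theorems rest on a local result. Let $\Sigma$ be a set whose elements have positive integral weights, and let $\Sigma_k$ be the subset of weight $k$. We call $\Sigma$ \emph{thick} if, for some $\epsilon>0$, the set of $k$ with $|\Sigma_k|\ge\epsilon k$ has positive upper density. For a two-dimensional crystalline representation $\rho$ of $G_{\Q_p}$ with Frobenius eigenvalues $\alpha,\beta$ put
\begin{equation}\label{Delta}
\Delta(\rho)=p^2+1-p\,(\alpha/\beta+\beta/\alpha).
\end{equation}

\begin{theorem}\label{local}
Let $p\ge5$. Let $\cZ$ be a smooth affinoid surface over a finite extension of $\Q_p$, and $w$ an analytic function on $\cZ$ without critical points. Let $\rho_1,\rho_2$ be families of two-dimensional representations of $G_{\Q_p}$ over $\cZ$, each with constant determinant and with Sen weights differing by $\pm w$. Let $\Sigma\subset\cZ$ be thick for the weight $w$. Assume that for $x\in\Sigma$ and $i=1,2$:
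\begin{itemize}
\item[\rm(a)] $\rho_{i,x}$ is absolutely irreducible and crystalline, and $\Delta(\rho_{i,x})\neq0$;
\item[\rm(b)] $\rho_i$ is not crystalline on the formal neighbourhood of $x$ in its fibre under $w$.
\end{itemize}
Then there is $r\in\Q^\times$ such that $\Delta(\rho_{1,x})=r^2\Delta(\rho_{2,x})$ for all $x$ in a thick subset of $\Sigma$.
\end{theorem}

\subsection{The method and its sources}

Let $p=v\bar v$ split in $K$. In Section \ref{coh} we show that a thick set of forms lies on a surface as in Theorem \ref{local}, where $\rho_1,\rho_2$ are the local representations at $v$ and $\bar v$. Each $\rho_i$ gives a differential equation on an annulus, with an exponent $\nu_i$. At a crystalline point of weight $k$ the exponents are essentially integers of size $O(k)$. A curve which contains a positive proportion of these lattice points must contain a line, so that $d\nu_2=r\,d\nu_1$ along the fibres of $w$.

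The functions $\nu_i$ are not analytic, but their singularities at the crystalline points determine $\Delta(\rho_i)$. This gives Theorem \ref{local}, which is proved in Sections \ref{ode} and \ref{crys}. In Section \ref{bc} we let $p$ vary and deduce that the forms are base changes.

Several ingredients are taken from earlier work. The use of the Bernstein centre on completed cohomology follows Pa\v sk\=unas \cite{Pa} and Pan \cite{Pan}. Lemma \ref{count} comes from the methods of \cite{AW,Fu} and is close to results in \cite{DPS}. The projectors in Lemma \ref{nf} are those of Dwork's construction of the Christol--Mebkhout exponents \cite[Ch.~13]{Ke}. The treatment of resonances is modelled on the perturbation theory of Hill's equation, the lattice point argument on Jarn\'\i k's, and Lemma \ref{priv} on Privalov's uniqueness theorem. Lemma \ref{first} is a form of the explicit reciprocity laws of Kato and Perrin-Riou.

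\section{Completed cohomology}\label{coh}

This section constructs the surface to which Theorem \ref{local} will be applied.

\subsection{Notation and known results}

We may assume that $\cK$ is a neat principal congruence subgroup. A prime $p\ge5$ is \emph{good} if it splits as $v\bar v$ and does not divide the level. Define $\Delta_v(\pi)$ by (\ref{Delta}) from the Satake parameters of $\pi_v$. It is non-zero because $\pi_v$ is generic, and it is invariant under unramified twists. We give $\pi\in\cA(n,\cK)$ the weight $k=n+1$.

If a thick set is divided into finitely many parts, one of them is thick. We may therefore fix the central character of $\pi$ and the parity $n_0\in\{0,1\}$ of $n$. Put $V_n=\Sym^n\otimes\det^{(n_0-n)/2}$. After a twist depending only on $n_0$, our forms occur in cohomology with coefficients dual to $V_n\otimes\overline V_n$.

Fix a good prime $p$, an isomorphism $\C\simeq\overline\Q_p$ and a large finite extension $L$ of $\Q_p$. Let $G_1,G_2$ be the copies of $\GL(2,\Q_p)$ at $v,\bar v$, and $U_i\subset G_i$ the copies of $\GL(2,\Z_p)$. Let $\Pi$ be the part of the first completed cohomology of tame level $\cK^p$ with our central character. It is an admissible unitary $L$-Banach representation of $G_1\times G_2$ \cite{Em1}.

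For compact open $U$, the space $\Hom_U(V_n\otimes V_{n'},\Pi)$ is the corresponding part of the classical $H^1$ of level $\cK^pU$. This follows from the spectral sequence of \cite{Em1}, since $\mathfrak{sl}_2\times\mathfrak{sl}_2$ has no cohomology in degrees one and two. For $n'\ne n$ there are only Eisenstein classes. Hence
\begin{equation}\label{eis}
\dim\Hom_U(V_n\otimes V_{n'},\Pi)=O_U(1)\qquad(n'\ne n).
\end{equation}

We use the following facts about $\GL(2,\Q_p)$. They are contained in \cite[Theorems 1.5, 1.10, 1.11]{Pa}, \cite[Theorem 1.3]{CDP} and \cite{Do}.
\begin{itemize}
\item[(L1)] The category of smooth locally admissible torsion representations with a given central character is a product of blocks. After enlarging $L$, a block is anti-equivalent to the category of compact modules over a ring which is finite over its centre. The centre is the deformation ring of a two-dimensional pseudocharacter of $G_{\Q_p}$ with fixed determinant.
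\item[(L2)] A point of the centre in characteristic zero is a semisimple representation $\rho$. The simple modules over it correspond to irreducible admissible unitary Banach representations. If $\rho$ is absolutely irreducible, there is just one, $\Xi(\rho)$. Otherwise they are constituents of the two unitary principal series attached to $\rho$. Their infinitesimal character is given by the Sen weights of $\rho$, and each contains $V_n$ at most once under $\GL(2,\Z_p)$.
\item[(L3)] Let $\pi_v$ be irreducible, generic and unramified. Then $\Xi(\rho)$ contains $V_n\otimes\pi_v$ if and only if $\rho$ is crystalline, with the weights attached to $V_n$ and the Frobenius eigenvalues attached to $\pi_v$. These weights differ by $n+1$.
\end{itemize}
The equivalence in (L1) extends to $G_1\times G_2$, with the completed tensor product of the two rings \cite[\S3.4]{Pan}. Only finitely many blocks occur in $\Pi$. Let $R$ be the product of their centres, and let $M$ be the module corresponding to the unit ball of $\Pi$. A point $x$ of the rigid space of $R$ is a pair $(\rho_{1,x},\rho_{2,x})$.

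\begin{lemma}\label{points}
The $R$-module $M$ is finitely generated. To each $\pi$ one can attach a point $x(\pi)$ in the support of $M$, so that the map $\pi\mapsto x(\pi)$ has bounded fibres and its image lies in an affinoid. If $\pi$ is ordinary neither at $v$ nor at $\bar v$, then $\rho_1,\rho_2$ are absolutely irreducible and crystalline at $x(\pi)$. Their weights differ by $n+1$, and their invariants $\Delta$ are $\Delta_v(\pi),\Delta_{\bar v}(\pi)$.
\end{lemma}

{\em Proof.} The cosocle of $M$ corresponds to the socle of an admissible smooth representation, so it is finite. Nakayama's lemma and (L1) give finite generation. The eigenspace $\Pi[x]$ corresponds to the fibre of $M$ at $x$. It therefore has bounded length, and its constituents are tensor products of representations as in (L2).

The ring $R$ commutes with $G_1\times G_2$ and with the Hecke operators. Hence it acts through some point $x(\pi)$ on a copy of $(V_n\otimes\pi_v)\otimes(V_n\otimes\pi_{\bar v})$ in $\Pi$ belonging to $\pi$. The bound for the fibres and the last assertions now follow from (L2) and (L3).

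Let $\Theta$ be the dual of the unit ball of $\Pi$. Let $I$ be the maximal ideal of the Iwasawa algebra of the first congruence subgroup of $U_1\times U_2$. The module $\Theta/I\Theta$ is finite, so there is $e$ such that $f^e\Theta\subset I\Theta$ for all $f$ in the radical of $R$. The form $\pi$ gives a map from $\Theta$ to the standard lattice in the dual of $V_n\otimes V_n$, which we may scale to be primitive. Since $I$ maps this lattice into $p$ times itself, we get $|f(x(\pi))|^e\le|p|$. These inequalities define an affinoid. \qed

\subsection{A finiteness lemma}

Let $H_b\subset G_2$ be the principal congruence subgroup of level $p^b$ in $\SL(2,\Z_p)$.

\begin{lemma}\label{count}
Let $\Pi'$ be an admissible Banach representation of $G_2$ such that $\dim\Hom_{H_1}(V_{n'},\Pi')$ is bounded along an infinite sequence of $n'$. Then $\Pi'$ does not contain uncountably many linearly independent closed subrepresentations, each having a non-zero locally analytic vector with the infinitesimal character of $V_n$.
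\end{lemma}

{\em Proof.} By \cite[Theorem 1.4]{Fu}, the dual $\Pi'^*$ is a torsion module over $L[[H_1]]$, and hence over every $L[[H_b]]$. Let $\hat U_b$ be the affinoid enveloping algebra of $p^{b-1}\mathfrak{sl}_2(\Z_p)$, modulo the infinitesimal character of $V_n$. The map $L[[H_b]]\to\hat U_b$ is injective. For $b=1$ this is \cite[Theorem 1.5]{Fu}, and the general case follows by composing with $\hat U_b\to\hat U_1$. Thus $X=\hat U_b\otimes_{L[[H_b]]}\Pi'^*$ is a finitely generated torsion module.

Let $\Xi$ be a subrepresentation of the given kind. The matrix coefficients of its analytic vector are rigid analytic on $H_{b-1}$ for some $b\ge2$. This gives $\hat U_b\otimes\Xi^*\ne0$. If there were uncountably many $\Xi$, one $b$ would serve for infinitely many. Then $X$ would surject onto direct sums of arbitrarily many non-zero modules.

The reduction of $\hat U_b$ is the coordinate ring of the nilpotent cone, a domain of dimension two. So the reduction of a lattice in $X$ has support of dimension at most one, and its multiplicity bounds the number of infinite-dimensional summands. The number of finite-dimensional summands is at most $\dim\Hom(X,V_n)<\infty$. This is a contradiction. \qed

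Since $L$ has only countably many finite extensions, the lemma also applies to subrepresentations defined over varying finite extensions of $L$.

\begin{lemma}\label{ord}
The number of $\pi\in\cA(n,\cK)$ which are ordinary at $v$, or at $\bar v$, is bounded.
\end{lemma}

{\em Proof.} Let $\Pi^{\rm ord}$ be the ordinary part of $\Pi$ with respect to the Borel subgroup of $G_1$. It is an admissible representation of $T_0\times G_2$, where $T_0$ is the diagonal torus of $U_1$ \cite{Em2}. Its locally algebraic vectors of dominant weight are the ordinary parts of those of $\Pi$ \cite[\S4]{BD}. Let $\chi_n$ be the highest weight of $V_n$. Each $\pi$ which is ordinary at $v$ contributes to the $\chi_n$-eigenspace of $\Pi^{\rm ord}$. By (\ref{eis}), this eigenspace satisfies the hypothesis of Lemma \ref{count}.

Repeat the proof of Lemma \ref{points} with the first factor of $R$ replaced by the Iwasawa algebra of $T_0$. We obtain a finitely generated module, and the ordinary forms give points $(\chi_n,\rho_2)$ in its support. They have bounded multiplicity and lie in an affinoid. On their Zariski closure the character determines the difference of the Sen weights of $\rho_2$, up to sign. By Lemma \ref{count}, the fibre of this closure over each $\chi_n$ is countable, hence finite. The characters vary in a one-dimensional space, so every component of the closure has dimension at most one. The finite fibres therefore have bounded cardinality. \qed

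\subsection{The surface}

\begin{proposition}\label{surface}
Assume Theorem \ref{local}. For every thick set of forms and every good prime $p$, there is $r\in\Q^\times$ such that $\Delta_v(\pi)=r^2\Delta_{\bar v}(\pi)$ on a thick subset.
\end{proposition}

{\em Proof.} Discard the ordinary forms by Lemma \ref{ord}. The remaining points $x(\pi)$ form a thick set. Let $\cZ_0$ be an irreducible component of their Zariski closure which contains a thick subset $\Sigma$. It lies in the support of $M$. By density, the squared differences of the Sen weights of $\rho_1$ and $\rho_2$ agree on $\cZ_0$. Since $\Sigma$ is thick, $\dim\cZ_0\ge2$.

Let $x\in\Sigma$ have weight $n+1$. Consider the points $x'\in\cZ_0$ near $x$ at which $\rho_1$ is crystalline with the same weights as at $x$. At such a point both representations are irreducible and $\Delta(\rho_{1,x'})\neq0$. The fibre of $M$ at $x'$ has a simple quotient, so $\Pi[x']$ contains $\Xi(\rho_{1,x'})\hat\otimes\,\Xi(\rho_{2,x'})$. By (L3), the representation $\Hom_{U_1}(V_n,\Pi)$ of $G_2$ contains $\Xi(\rho_{2,x'})$ in its $x'$-eigenspace. This subrepresentation has the infinitesimal character of $V_n$. By (\ref{eis}) and Lemma \ref{count}, there are only countably many such $x'$. The same holds with the two places exchanged.

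Near $\rho_{1,x}$ the deformation space is smooth of dimension three, and the crystalline locus is a smooth closed curve \cite{Ki}. That curve is locally cut out by two equations, and its preimage in $\cZ_0$ has dimension zero at $x$. Hence $\dim\cZ_0=2$.

Now pass to a normal finite cover of a component on which the difference $w$ of the Sen weights is defined, and over whose function field both pseudocharacters come from representations. We can lift a thick subset of $\Sigma$ so that $w$ is the weight. The reflexive hulls of stable lattices give families $\rho_1,\rho_2$ over the smooth locus. There are finitely many singular points, and $w$ has finitely many critical values. Remove the fibres over small discs around the corresponding values of $w$. This leaves a smooth affinoid with a thick subset.

Condition (a) of Theorem \ref{local} holds by Lemma \ref{points}. If (b) failed, a curve through $x$ would map into the closed crystalline locus, contrary to the countability just proved. \qed

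\section{Differential equations on an annulus}\label{ode}

This section studies how the exponent of a differential equation of rank two varies in a family. We use Berkovich spaces over a complete algebraically closed field $F\supset\Q_p$, which we enlarge whenever a point is to be made rational. Its valuation ring is $\O$, and $|p|=1/p$. The archimedean absolute value of an integer is written $|\cdot|_\infty$.

\subsection{Normal forms}

Fix $\mu>0$. Let $\cA_b$ be the ring of analytic functions on $p^{-b\mu}\le|z|\le p^{b\mu}$, with supremum norm $\|\cdot\|_b$. Put $\theta=z\,d/dz$. Consider $\cL=\theta+A$, where $A$ is a $2\times2$ matrix of trace zero over $\cA_3$ depending analytically on a point $x$ of an affinoid $\cY$. Positive constants $C,c$ depend only on this family and may change from line to line.

Write the generic radius of convergence on the circle $|z|=\varrho$ as $\varrho p^{-u}$, with $u\ge0$. The operator norms on that circle satisfy
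\begin{equation}\label{DR}
(Cb)^{-1}p^{bu}\le\Bigl\|\binom{\cL}{b}\Bigr\|\le Cb\,p^{bu}\qquad(b\ge1).
\end{equation}
The upper bound is the theorem of Dwork and Robba \cite[Ch.~IV]{DGS}. The lower bound is the submultiplicativity of the norms of the powers of $z^{-1}\cL$. It follows that $u$ is continuous in $(x,\varrho)$ and satisfies the maximum principle in $x$.

\emph{We assume throughout that $u$ is everywhere sufficiently small in terms of $\mu$ and $\|A\|_3$.} As a function of $\log_p\varrho$ it is convex and piecewise linear, with slopes in $\frac12\Z$ \cite[Theorem 11.3.2]{Ke}. It is therefore independent of $\varrho$ on the annulus of $\cA_2$.

Let $\delta(x)$ be the largest distance from $\Z_p$ of a point in the spectrum of $\cL$ on $\cA_0^2$. By the holomorphic functional calculus \cite[Ch.~7]{Bk}, $u$ is the limit of $b^{-1}\log_p\max|\binom Xb|$, with the maximum taken over the spectrum. This is a continuous increasing function of $\delta$, with the value $p^{-j}/(p-1)$ at $\delta=p^{-j}$. In particular, $\delta$ is continuous and satisfies the maximum principle.

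The \emph{levels} $j$ below are large integers. At level $j$ we write $a\approx a'$ if $|a-a'|\le p^{-cp^{j/3}}$. For vectors and operators this refers to the circle $|z|=1$.

\begin{lemma}\label{nf}
Let $B$ be a point, a closed disc or a closed annulus in $\cY$ on which $\delta\le p^{-j}$. There is an integer $m$ with $|m|_\infty\le p^j/2$ and the following properties.
\begin{enumerate}
\item For each $x\in B$ there is a basis $y_1,y_2$ of $\cA_1^2$, whose matrix and its inverse have norm at most $p^{Cj}$, in which
\[
\cL\approx\theta+\begin{pmatrix}\alpha&\beta z^{-m}\\ \gamma z^{m}&-\alpha\end{pmatrix},\qquad|\alpha|\le p^{Cj},\quad|\beta|,|\gamma|\le p^{Cj-\mu|m|_\infty}.
\]
Define $\lambda$ by $\lambda^2=(\alpha-m/2)^2+\beta\gamma$. Then $|\lambda|\le p^{-j}$, and the spectrum of $\cL$ agrees with $\pm\lambda+\Z_p$ up to $\approx$. In particular $\delta=\dist(\lambda,\Z_p)$, unless both are $\approx0$.
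\item Let $\|y\|_0=1$, $\|y\|_1\le p^{\mu J}$ and $(\cL-\lambda')y\approx0$. Then $\lambda'\approx i/2\pm\lambda$ for an integer $i$ with $|i|_\infty\le|m|_\infty+2J+Cj$.
\item There is an analytic function $Q$ on $B$ with $Q\approx\lambda^2$. If $|m|_\infty\ge p^{j/3}$, there is an analytic function $\ell$ on $B$ with $\ell\approx\pm\lambda$.
\end{enumerate}
\end{lemma}

{\em Proof.} First fix $x$. If $\zeta^{p^j}=1$, then by (\ref{DR}) the series $\zeta^{\cL}=\sum_b(\zeta-1)^b\binom{\cL}{b}$ converges on $\cA_2^2$, with norm at most $Cp^j$. It is the parallel transport along $z\mapsto\zeta z$. These operators form a semilinear group action which commutes with $\cL$ and respects exterior products. For $a\in\Z/p^j$ let $P_a$ be the projector on which they act by $\zeta^a$. For the standard basis $e_1,e_2$ we have
\[
1=\sum_aP_ae_1\wedge P_{-a}e_2 .
\]
Each summand is a Laurent series in $z^{p^j}$ of norm at most $p^{Cj}$ in $\cA_2$. One of them has a constant term of absolute value at least $1$, and this term dominates in $\cA_1$. For this $a$, put $y_1=P_ae_1$, $y_2=P_{-a}e_2$ and $m\equiv2a$. In this basis the matrix entries are bounded by $p^{Cj}$ in $\cA_1$, and their exponents are congruent to $0$ or $\mp m$ modulo $p^j$. Keeping one term in each entry gives the stated form.

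The approximating operator is a direct sum of blocks spanned by $z^iy_1$ and $z^{i+m}y_2$, with eigenvalues $i+m/2\pm\lambda$. Its resolvent has norm at most $p^{Cj}$ times the inverse square of the distance to $\pm\lambda+\Z_p$. Comparing resolvents and Riesz projectors gives the assertion on the spectrum. The same comparison applies on the image of $P_a$, which is the sum of the blocks with $p^j\mid i$. There the spectrum of $\cL$ lies in $a+p^j\O$, because $\zeta^{\cL}=\zeta^a$. Hence $|\lambda|\le p^{-j}$.

For (2), expand $y$ in the new basis. Its largest coefficient has size at least $p^{-Cj}$ and index at most $J+Cj$ in absolute value. The characteristic polynomial of the block containing this coefficient is $\approx0$ at $\lambda'$.

Now let $x$ vary. For a finite set $I\subset\Z$ let $\chi_I$ be the projection onto the span of the $z^ie_1,z^ie_2$ with $i\in I$. The functions $t_b=\tr(\chi_{\{0\}}P_b)$, $b\in\Z/p^j$, are analytic on $B$ and have sum $2$. The Laurent coefficients of the change of basis decay like $p^{Cj-\mu|i|_\infty}$. Hence $|t_b(x)|\ge1$ implies that $b$ is within $Cj$ of $\pm a(x)$ in the cyclic group $\Z/p^j$.

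For every $x$ some $|t_b(x)|$ is at least $1$, and then the same holds at a Shilov point of $B$. As $B$ is connected and has at most two Shilov points, all $a(x)$ are within $Cj$ of $\pm a$ for a single $a$. Exchange $y_1,y_2$ if necessary and multiply them by $z^{\pm i}$ with $|i|_\infty\le Cj$. This makes $a$ and $m$ independent of $x$.

Finally put $Q=\frac12\tr(\chi_IP_a(\cL-m/2)^2)$, where $I$ is the interval of length $p^j$ centred at $m/2$. By the same decay, only the block $i=0$ contributes, up to $\approx$, and it contributes $\lambda^2$. If $|m|_\infty\ge p^{j/3}$, then $\beta\gamma\approx0$. In this case put $\ell=\tr(\chi_IP_a(\cL-m/2))$ with $I=\{i:|i|_\infty\le|m|_\infty/2\}$. Then $\ell\approx\alpha-m/2$. \qed

\medskip
We next define the exponent. Suppose that on $|z|=1$, in some basis,
\begin{equation}\label{pert}
\cL=\theta+\operatorname{diag}(\lambda_1,\lambda_2)+A',\qquad\|A'\|_0<\dist(\lambda_1-\lambda_2,\Z_p),
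\end{equation}
with $\lambda_1,\lambda_2$ independent of $z$. The Riccati equation for a stable line spanned by $(1,y)$, or by $(y,1)$, is then solved by the contraction principle. So $\cA_0^2$ is the sum of two stable lines, which depend analytically on the data. The constant terms of the connection on these lines are $\lambda_i+O(\|A'\|_0)$. The decomposition is unique, since all horizontal endomorphisms are diagonal. The constant terms are therefore well defined modulo $\Z$, and we denote them by $\pm\nu$.

\begin{lemma}\label{expo}
For a vector field $\partial$ on $\cY$, the function $q=(\partial\nu)^2$ is defined and analytic on the open set $\{\delta>0\}$. Let $\cY$ be a polydisc. Then $\max(\delta,p^{-j-1})$ is constant on balls of radius $p^{-Cj}$. If $B$ is a disc as in Lemma \ref{nf}, of radius at least $p^{-Cj}$ and tangent to $\partial$, then $q\approx(\partial Q)^2/4Q$ at the points of $B$ with $\delta\ge p^{-j-1}$.
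\end{lemma}

{\em Proof.} Let $p^{-j-1}\le\delta(x)\le p^{-j}$. In the normal form replace $y_2$ by $z^my_2$ and diagonalize the resulting constant matrix. This costs a factor of at most $p^{Cj}$. Hence (\ref{pert}) holds on a ball of radius $p^{-Cj}$ about $x$, where $\delta$ is constant and $\nu$ is analytic. If $x$ is not rational, approximate the basis by one defined on an \'etale neighbourhood of $x$. The function $q$ is canonical, so it descends.

At the Gauss point of a disc of radius $p^{-Cj}$ about $x$ in $B$, the two descriptions of the spectrum give $\nu\approx a\pm\sqrt Q$ with $a\in\Z_p$. This then holds on the whole disc, and Cauchy's estimate proves the last assertion. \qed

\begin{lemma}\label{three}
Let $\cX$ be a connected smooth affinoid curve in $\cY$. If $\delta$ does not vanish identically on $\cX$, then all its zeros are of type $1$. In particular $\{\delta>0\}$ is connected in $\cX$.
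\end{lemma}

{\em Proof.} After enlarging $F$, any two points not of type $1$ are joined by a path made up of finitely many skeleta of annuli. It suffices to show that if $\delta$ vanishes at the end $0$ of such a skeleton, then it vanishes on an initial segment.

Suppose that $\delta\le p^{-j}$ on $[0,b_j]$. Apply Lemma \ref{nf} to the closed annulus from a point very near $0$ to $b_j$. At its first end we have $Q\approx a^2$ for some $a\in\Z_p$. The function $\log|Q-a^2|$ is convex and non-positive on the skeleton. Hence $|Q-a^2|\le p^{-cp^{j/3}/j^2}$ up to the point $b_{j+1}=(1-j^{-2})b_j$, and so $\delta\le p^{-j-1}$ on $[0,b_{j+1}]$. The sequence $b_j$ has a positive limit. \qed

\subsection{The tree of discs}

Let $\D$ be a closed disc in $\cY$ on which $\delta$ is not identically zero. Let $\cC$ be the zero set of $\delta$ in $\D$. By Lemma \ref{nf} and induction, for $p^{-j}<\max_\D\delta$ the set $\{\delta\le p^{-j}\}$ is a finite disjoint union of closed discs. We call them \emph{$j$-discs}, and the $(j+1)$-discs in a $j$-disc are its \emph{children}.

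For each $j$-disc $B$ fix $m$ and $Q$ as in Lemma \ref{nf}. The \emph{degree} $d(B)$ is the degree of $Q:B\to p^{2j}\O$. Since $\delta=\dist(\sqrt Q,\Z_p)$, the slopes of $\log\delta$ in the residue classes of $B$ add up to $p\,d(B)/2$. Thus the degree depends only on $\delta$.

The function $Q$ also describes the $j'$-discs $B'\subset B$ for $j<j'\le j^5$. They are the components of the preimages of the discs $(a+p^{j'}\O)^2$ with $a\in p^j\Z_p$. Let $e$ be the degree of $Q$ on $B'$. If $a\in p^{j'}\Z_p$, we call $B'$ \emph{central} in $B$, and the slope formula gives $d(B')=e$. Otherwise it gives $d(B')=2e$. It follows that
\[
\tau(B)=p^{-j}d(B)
\]
defines a measure $\tau$ on $\cC$. The $j'$-discs over $(a+p^{j'}\O)^2$ have total measure $d(B)p^{-j'}$ in the central case, and twice this otherwise.

Call $B$ \emph{resonant} if $|m|_\infty<p^{j/3}$. Call it \emph{regular} if it is not resonant and $d(B)=2$. If $B$ is not resonant, then $d(B)=2\deg\ell$, so its children have degree at most $d(B)$. If $B$ is regular, then $\ell$ is an isomorphism onto $p^j\O$. In that case there are $p$ children, of degree $2$ and radius $\rad(B)/p$, and they lie in distinct residue classes. On a regular child the two functions $\ell$ agree up to sign, a constant and $\approx$, as one sees by comparing spectra at the Gauss point. So their derivatives agree up to sign and $\approx$.

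\begin{lemma}\label{res}
A resonant $j'$-disc is central in its ancestor of level $j=\lceil j'/2\rceil$. For every point of $\cC$, the $j$-disc containing it has degree at most $j^2$ for infinitely many $j$.
\end{lemma}

{\em Proof.} Let $m',\lambda'$ belong to a point of the resonant disc. An eigenvector of the block $i=0$ at level $j'$ has the approximate eigenvalue $m'/2+\lambda'$. It satisfies Lemma \ref{nf}(2) at level $j$ with $J=|m'|_\infty+Cj$. Hence $\lambda'\approx i/2\pm\lambda$ with $|i|_\infty\le p^j/2+3p^{j'/3}+Cj<p^j$. Both $\lambda$ and $\lambda'$ lie in $p^j\O$, so $i=0$ and $|\lambda|\le p^{-j'}$.

If $B'$ is a child of $B$, then $\rad(B)/\rad(B')\le p^{2/d(B')}$. The radii tend to zero by Lemma \ref{three}. So the sum of the reciprocal degrees diverges, which gives the second assertion. \qed

\begin{lemma}\label{reg}
\begin{enumerate}
\item Let $B'$ be a child of a $j$-disc $B$ with $d(B)\le j^2$. The points of $\cC\cap B'$ lying in a non-regular disc of level at least $j^5$ have measure $O(p^{-j/3})$ relative to $B'$. This holds for $\tau$, and also for the Haar measure of $\Z_p$ if $\D$ is a disc in the affine line.
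\item For every $\epsilon>0$ there is $j_1$ such that the points of $\cC$ lying in a non-regular disc of level at least $j_1$ have $\tau$-measure at most $\epsilon$. Here $j_1$ depends on $\D$ only through $\max_\D\delta$ and $\tau(\cC)$.
\end{enumerate}
\end{lemma}

{\em Proof.} (1) Normalize $\rad(B')=1$, so that $\rad(B)\ge p^{1/j^2}$. The derivative $Q'$ has norm at most $p^{-2j}$ on $B$, and at least $p^{-2j-2}/j^2$ on $B'$. By Jensen's formula it has at most $j^3$ zeros in $B'$. Remove the discs of radius $p^{-j}$ about the zeros of $Q$ and $Q'$ in $B'$. On each of them $Q$ varies by at most $p^{-3j}$, so its $\tau$-measure is $O(j^2p^{-3j/2})$. As $\tau(B')\ge p^{-j-1}$, the removed set is small enough for both measures.

At the remaining points $|Q|,|Q'|\ge p^{-2j^4}$. Hence $\sqrt Q$ maps a disc about such a point isomorphically onto a disc of radius at least $p^{-5j^4}$. So the discs containing the point at levels from $j^5/2$ to $j^5$ have degree $2$, and successive radii have ratio $p$. This pattern continues up to and including the first resonant level $j'\ge j^5$, if there is one. By Lemma \ref{res}, each disc of degree $2$ at level $\lceil j'/2\rceil$ contains at most one such resonant disc. Its relative measure and its relative radius are $p^{-\lfloor j'/2\rfloor}$. Summing over $j'\ge j^5$ proves (1).

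(2) By Lemma \ref{res}, the resonant discs of levels at least $j_0$ have total measure at most $\epsilon/2$ if $j_0$ is large. Outside them the degrees do not increase after level $j_0$, so they are at most $p^{j_0}\tau(\cC)$. Apply (1) at a sufficiently large level $j$. \qed

\begin{lemma}\label{priv}
Let $\cT$ be a rooted tree of discs. Suppose that each $B\in\cT$ has $p$ distinguished subdiscs of radius $\rad(B)/p$ in distinct residue classes, among which are its successors in $\cT$. Suppose that $\cT$ has at least $\epsilon p^b$ members of depth $b$ for every $b$. Let $f$ be analytic on an open set which contains, for each $B\in\cT$, the complement of the distinguished subdiscs in $B$ and their Gauss points. Assume that $f$ is bounded on all these Gauss points, and tends to zero on the Gauss points of members of $\cT$ as the depth grows. Then $f$ vanishes at the Gauss point of some member of $\cT$.
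\end{lemma}

{\em Proof.} Embed $\cT$ in the rooted $p$-ary tree and consider the simple random walk on the latter. The ends of $\cT$ have measure at least $\epsilon$, so the walk converges to one of them with positive probability. On this event the conditional probability of doing so tends to $1$ almost surely. At a vertex outside $\cT$ that probability is at most $1/p$. Hence there is a vertex $B$ from which the walk stays in $\cT$, away from the root, with positive probability.

Scale $f$ so that its bound is $1$. On the Gauss points, $-\log|f|$ is non-negative. It is superharmonic at the members of $\cT$ other than the root, because $\log|f|$ is subharmonic and all edges have the same length. Stop the walk from $B$ when it reaches the root or leaves $\cT$. Along it, $-\log|f|$ is a non-negative supermartingale which tends to infinity with positive probability. So its initial value is infinite. \qed

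\section{Crystalline points}\label{crys}

This section contains the proof of Theorem \ref{local}. We work over $F=\C_p$ and drop the index $i$ when one family is being considered.

\subsection{The differential equation of a family}

The family $\rho$ has a $(\varphi,\Gamma)$-module $D$, which is a vector bundle on $\cZ\times\{r_0\le|T|<1\}$ \cite{BC,KPX}. Put $t=\log(1+T)$. The Lie algebra of $\Gamma$ gives an operator $\nabla$, and $\nabla\,dt/t$ is a connection with poles only where $1+T$ is a $p$-power root of unity. Let $\mathcal B_h$ be the open annulus between the primitive $p^h$-th and $p^{h+1}$-th roots of unity. Fix a large $h$, the same for both families, and a closed subannulus of $\mathcal B_h$ with coordinate $T=T_0z^2$.

Locally on $\cZ$ the bundle is free on this subannulus. The determinant is constant and crystalline. So after twisting by a power of $t^{1/2}$, which is analytic in $z$, the connection takes the form $\cL=\theta+A$ with $\tr A=0$. At $x\in\Sigma$ the bundle $D[1/t]$ is generated by the horizontal sections $D_{\rm cris}$ \cite{Be1}. Hence $u=0$ at $x$, on every circle.

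\begin{lemma}\label{growth}
At $x\in\Sigma_k$ there is $y\ne0$ with $\cL y=0$ and $\|y\|_1\le p^{Ck}\|y\|_0$.
\end{lemma}

{\em Proof.} Let $y\in D_{\rm cris}$ be an eigenvector of $\varphi$. The weights and the valuations of the eigenvalues are $O(k)$. So $t^by\in D$ for some $b=O(k)$, and $\varphi(t^by)$ is $t^by$ times a scalar of valuation $O(k)$. On a fixed compact range of annuli, embed $D$ as a direct summand of a free module. Let $\psi(\sigma)$ be the logarithm of the norm of $t^by$ on $|T|=p^{-\sigma}$. Then $\psi$ is convex. Since $\varphi^*D\simeq D$, we have $\psi(\sigma/p)=\psi(\sigma)+O(k)$, uniformly in $x$. Apply this on the ranges adjacent to $\mathcal B_h$ on both sides. Convexity shows that the slopes of $\psi$ on $\mathcal B_h$ are $O(k)$. The powers of $t$ change them by $O(k)$. \qed

Let $x\in\Sigma$. Let $\Phi$ be the Frobenius on $D_{\rm cris}$, and let $\mathfrak e$ be the space of endomorphisms of $D_{\rm cris}$ of trace zero. A class $X\in H^1(G_{\Q_p},\Ad^0\rho_x)$ gives a first order deformation of $\cL$. In a horizontal basis this is a matrix $\dot A$. Its constant term $N(X)\in\mathfrak e$ does not depend on the trivialization of the deformation, and the other terms can be removed on $|z|=1$ by a change of basis. Write $\dot w(X)$ for the derivative of the difference of the Sen weights.

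\begin{lemma}\label{first}
There is a linear form $\phi$ such that
\begin{equation}\label{quad}
\cQ(X):=-\det N(X)=\frac{p^{2h}(p-1)^2}{\Delta(\rho_x)}\bigl(\dot w(X)^2-\phi(X)^2\bigr).
\end{equation}
If $\dot w(X)=\phi(X)=0$, then $X$ is a crystalline deformation.
\end{lemma}

{\em Proof.} The deformation changes $\varphi$ and $\nabla$ by sections $a,b$ of $\operatorname{End}^0D$ with $(\varphi-1)b=\nabla a$. Regard $\omega=b\,dt/t$ as a meromorphic form with values in $\mathfrak e$, and let $N_h$ be its residue on $\mathcal B_h$. Then $N(X)=2N_h$. We have $\varphi\omega-\omega=da$, and $\varphi:\mathcal B_{h+1}\to\mathcal B_h$ has degree $p$. Hence $N_{h+1}=p\varphi(N_h)$, where $\varphi$ acts on $\mathfrak e$ as conjugation by $\Phi$.

At a primitive $p^{h+1}$-th root of unity, $\varphi^{-h-1}b$ expands as an element of $\Fil^0(\mathfrak e((t)))$ \cite{Be2}. The residue of $\omega$ there is $\varphi^{h+1}(W)$, where $W\in\Fil^0\mathfrak e$ is the coefficient of $t^0$. This element is the image of $X$ in $H^1(G_{\Q_p},B_{\rm dR}\otimes\Ad^0\rho_x)\simeq\mathfrak e$, so it is the same for all these roots. Its class in $\operatorname{gr}^0\mathfrak e$ is the first variation of the Sen weights. Thus $-\det W=\dot w^2/4$. The residue theorem gives
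\[
(p\varphi-1)N_h=N_{h+1}-N_h=p^h(p-1)\varphi^{h+1}(W).
\]
Suppose that $\Phi=\operatorname{diag}(\alpha,\beta)$. Let $W$ have diagonal entries $\pm W_0$ and off-diagonal entries $W_\pm$. Put $\kappa=(p-1)^2/\Delta$ and note that $\Delta=(p\alpha/\beta-1)(p\beta/\alpha-1)$. Then
\[
-p^{-2h}\det N_h=W_0^2+\kappa W_+W_-=\kappa\Bigl(-\det W-\frac{p}{(p-1)^2}\,\frac{\tr(\Phi W)^2}{\det\Phi}\Bigr).
\]
The identity between the outer terms is rational in $\Phi$, so it holds for all $\Phi$ with $\Delta\ne0$. This gives (\ref{quad}), with $\phi$ a non-zero multiple of $\tr(\Phi W)$.

If $\dot w=0$, then $W\in\Fil^1\mathfrak e$. If moreover $W\ne0$ and $\tr(\Phi W)=0$, then $\Phi$ preserves the Hodge line. By weak admissibility this contradicts the irreducibility of $\rho_x$. Hence $W=0$, and $X$ is de Rham. Since $\Delta\ne0$ we have $H^1_g=H^1_f$ \cite[\S3]{BK}, so $X$ is crystalline. \qed

\begin{lemma}\label{fibre}
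Let $s$ be a coordinate at $x\in\Sigma$ on the fibre of $w$. There is $e\ge1$ such that, in a suitable basis on $|z|=1$, we have $A=s^eN+O(s^{e+1})$ with $N$ constant and $\det N\ne0$. At the Gauss point of $|s|\le\varrho$, for small $\varrho$, we have $\delta=|\det N|^{1/2}\varrho^e$ and $(d\nu/ds)^2\ne0$. If $e=1$, then $\phi(d/ds)\ne0$.
\end{lemma}

{\em Proof.} By (b) there is a largest $e$ such that $\rho$ is crystalline modulo $s^e$. Lift its filtered $\varphi$-module modulo $s^{e+1}$, keeping the determinant fixed. The connection of this crystalline lift is trivial. The family differs from the lift by $s^eX$, where $X$ is not crystalline and $\dot w(X)=0$. By Lemma \ref{first} we have $\phi(X)\ne0$ and $\det N(X)\ne0$. The remaining assertions follow from (\ref{pert}) and Cauchy's estimate. \qed

\subsection{Reduction to a bidisc}

By compactness, there is a Berkovich point of $\cZ$ all of whose neighbourhoods contain a thick subset of $\Sigma$. By continuity, $u=0$ at this point for both families and on every circle. So Section \ref{ode} applies on a neighbourhood. By the tubular neighbourhood theorem \cite{Kie}, we may take it of the form $\cX\times\D$. Here $\cX$ is a connected smooth affinoid curve and $w$ is the coordinate on the disc $\D$. We may also assume that $\cX$ has a nowhere vanishing vector field $\partial$. We form $q$ with this vector field, and replace $\Sigma$ by its intersection with $\cX\times\D$.

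\begin{lemma}\label{degen}
For each of the two families, the compact set $\cW$ of those $w\in\Z_p\cap\D$ for which $\delta$ vanishes on $\cX\times\{w\}$ has Haar measure zero.
\end{lemma}

{\em Proof.} Let $k$ be the weight of a point of $\Sigma$. Let $\eta$ be the Gauss point of a closed disc $\D'\subset\cX$. By Lemmas \ref{fibre} and \ref{three}, $\delta(\eta,k)>0$. Extend scalars so that $\eta$ lifts to a rational point, and consider the tree of discs in $\{\eta\}\times\D$. Its set $\cC$ contains $\cW$.

Suppose that $\cW$ has positive measure. Apply Lemma \ref{res} at a density point of $\cW$, and then Lemma \ref{reg}(1). We find a subset of $\cW$ of positive measure which lies in one disc and meets only regular discs from that level on. Let $\cT$ be the tree of these discs. Their radii are proportional to $p^{-j}$, so $\cT$ has the size required in Lemma \ref{priv}.

Let $B\in\cT$ have level $j$. It is centred in $\Z_p$, so its Gauss point lies over the Shilov point of $\D'\times B$. Hence $\delta\le p^{-j}$ on this bidisc. On each disc $\D'\times\{w\}$ with $w\in B$ we therefore have a function $Q$ with $|Q|,|\partial Q|\le Cp^{-2j}$. Lemma \ref{expo} gives $|q|\le Cp^{-2j}$ at the Gauss points of $B$ and of its children.

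By Lemmas \ref{priv} and \ref{three}, $q$ vanishes on the part of $\{\eta\}\times\D$ where $\delta>0$. In particular $q(\eta,k)=0$. Thus $q$ vanishes on the connected set $\{\delta>0\}$ in $\cX\times\{k\}$. This contradicts Lemma \ref{fibre}. \qed

Delete the points of $\Sigma$ whose weight lies in a compact open neighbourhood of $\cW_1\cup\cW_2$ of sufficiently small measure. The rest is thick. Choose again a point all of whose neighbourhoods contain a thick subset. It is a zero of $\delta_1$ and $\delta_2$, and it lies in a fibre on which neither vanishes identically. By Lemma \ref{three} it has type $1$.

We may therefore assume that $\cX$ is a closed disc with coordinate $s$, and that $\partial=d/ds$. Shrink $\D$, using Lemma \ref{expo}. Then $\delta_1,\delta_2$ are positive at the Gauss point $\eta$ of every fibre, and $\max\delta_i$ and $\tau_i(\cC_i)$ are the same in all fibres.

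\subsection{Proof of Theorem \ref{local}}

Fix $\epsilon>0$ such that $\mathcal N=\{k:|\Sigma_k|\ge2\epsilon k\}$ has positive upper density. Constants may now depend on $\epsilon$. All discs are taken in the fibre $w=k$, for large $k\in\mathcal N$.

\medskip
\emph{Step 1: most points lie in regular discs.} Let $J$ be the least integer with $p^J\ge C_0k$, for a large constant $C_0$. Let $x\in\Sigma_k$. By Lemmas \ref{growth} and \ref{nf}(2), at every level $j\le J$ we have
\begin{equation}\label{int}
2\lambda(x)\approx\text{an integer of archimedean size }O(k).
\end{equation}
At levels $j\ge J$ the same lemmas give an integer of archimedean size less than $p^j$. As $|\lambda|\le p^{-j}$, this integer is zero. Hence from level $J$ on, each disc containing $x$ is central in its parent.

The central children of a disc $B$ have total degree $d(B)$, and distinct points eventually lie in distinct discs. So a $J$-disc $B$ contains at most $d(B)=p^J\tau(B)$ points of $\Sigma_k$. By Lemma \ref{reg}(2), there is $j_1$, independent of $k$, with the following property. After deleting at most $\epsilon k$ points, all discs of levels $j_1\le j\le J$ which contain one of the remaining points are regular, for both families. The remaining points form a thick set $\Sigma'$.

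For $x\in\Sigma'$ the degrees stay at most $2$ beyond level $J$. So the radii decrease by a factor of at least $p$ at each step. This forces $e=1$ in Lemma \ref{fibre}. Thus
\begin{equation}\label{trans}
\phi_1(\partial)\ne0,\qquad\phi_2(\partial)\ne0\qquad\text{at every }x\in\Sigma'.
\end{equation}

\emph{Step 2: a linear relation.} Put $j^*=\lfloor\frac1{10}\log_pk\rfloor$. For $x\in\Sigma'_k$, let $\ell_i$ be the function of Lemma \ref{nf} on the $j^*$-disc of the $i$-th family containing $x$. Put $\sigma_i(x)=\partial\ell_i(x)$. The regular $j$-discs under consideration have radius $\asymp p^{-j}$, so $|\sigma_i(x)|\asymp1$.

Keep one point of $\Sigma_k'$ in each $J$-disc of the first family that it meets. This leaves at least $\epsilon k/2$ points. For a suitable constant $b$ there are at most $\epsilon k/4$ discs of level $J-b$. So at least $\epsilon k/4$ of these points $x$ share their $(J-b)$-disc with another such point $x'$. Then $|s(x')-s(x)|\asymp1/k$.

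By (\ref{int}), $2\ell_i(x')-2\ell_i(x)$ equals an integer $a_i$ up to an error smaller than any power of $1/k$. We have $|a_i|_\infty=O(k)$ and $|a_i|\asymp1/k$. Therefore $r=a_2/a_1$ lies in a finite subset of $\Q^\times$ which is independent of $k$. Taylor's formula, with $|\partial^2\ell_i|=O(p^{j^*})$, gives
\begin{equation}\label{slope}
\sigma_2(x)=r\sigma_1(x)+O(k^{-1/2}).
\end{equation}
Hence (\ref{slope}) holds with a single $r$ on a set $\Sigma''_k$ of at least $ck$ points.

\medskip
\emph{Step 3: the relation holds identically.} Let $x\in\Sigma_k''$ and $2j_1\le j\le j^*$, with $j$ larger than a suitable constant. The derivative at $x$ of the function $\ell$ of level $\lceil j/2\rceil$ is $\approx\pm\sigma_i(x)$. Apply Taylor's formula to this function on the $j$-disc containing $x$. At the points of this disc with $\delta_i\ge p^{-j-1}$ we obtain
\[
\delta_i=\dist\bigl(\sigma_i(x)(s-s(x)),\Z_p\bigr),\qquad q_i=\sigma_i(x)^2+O(p^{-j/2}).
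\]
Now use (\ref{slope}), for $j$ between a constant $j_2$ and $j^*-O(1)$. The $j$-disc of the first family containing $x$ is also the $(j+v_p(r))$-disc of the second, with the same children. At the Gauss points of this disc and of its children, the function
\[
f=q_2-r^2q_1
\]
is $O(p^{-j/2})$. By Step 1, each such disc contains $O(kp^{-j})$ points of $\Sigma_k''$. So there are at least $cp^j$ of them.

Let $k_0\in\Z_p$ be an accumulation point of $\mathcal N$. By Lemma \ref{expo}, for fixed $j$ the $j$-discs in the fibre $k$ coincide with those in the fibre $k_0$ once $k$ is close to $k_0$. Choose a sequence $k\to k_0$ along which $r$ is constant and, for each $j$, the set of $j$-discs meeting $\Sigma_k''$ is eventually constant. In the fibre $k_0$ we obtain a finite union of trees, one of which has the size required in Lemma \ref{priv}. The bounds for $f$ pass to the limit by continuity. So $f$ vanishes at a Gauss point in this fibre. By Lemma \ref{three} it vanishes on the whole part of the fibre where $\delta_1\delta_2>0$. In particular $f(\eta,k_0)=0$.

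The closure of $\mathcal N$ in $\Z_p$ has positive measure, so $\mathcal N$ has uncountably many accumulation points. One value of $r$ therefore occurs for infinitely many $k_0$. For this $r$, the analytic function $f(\eta,w)$ has infinitely many zeros on the closed disc $\D$, and so it vanishes. Applying Lemma \ref{three} in each fibre gives
\begin{equation}\label{ident}
q_2=r^2q_1\qquad\text{on }\{\delta_1\delta_2>0\}\subset\cX\times\D .
\end{equation}

\emph{Step 4: conclusion.} Let $x\in\Sigma'$. In suitable bases on $|z|=1$ we have $A_i(x+X)=N_i(X)+O(|X|^2)$. Fix a tangent vector $X$ with $\cQ_1(X)\cQ_2(X)\neq0$. Let $\xi\to0$ through scalars whose valuations lie in a fixed class modulo $\Z$, chosen so that neither $\xi\sqrt{\cQ_i(X)}$ has integral valuation.

Then (\ref{pert}) applies on a ball of radius $\asymp|\xi|$ about $x+\xi X$. On this ball $\delta_i>0$ and $\nu_i=\pm\sqrt{\cQ_i}+O(|\xi|^2)$, where $\cQ_i$ is evaluated on the displacement from $x$. By Cauchy's estimate and (\ref{quad}),
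\[
\lim_{\xi\to0}q_i(x+\xi X)=\frac{p^{2h}(p-1)^2\phi_i(\partial)^2}{\Delta(\rho_{i,x})}\cdot\frac{\phi_i(X)^2}{\dot w(X)^2-\phi_i(X)^2}.
\]
By (\ref{trans}), each $\phi_i$ is linearly independent of $\dot w$. By (\ref{ident}), these two rational functions of $X$ differ by the factor $r^2$. Their zeros show that $\phi_1$ and $\phi_2$ are proportional. Their poles then show that $\phi_2=\pm\phi_1$. Comparing the constants gives $\Delta(\rho_{1,x})=r^2\Delta(\rho_{2,x})$. \qed

\section{Base change}\label{bc}

We now combine the relations at all good primes.

\medskip
{\em Proof of Theorem \ref{main}.} Suppose that the genuine forms are thick. Fix their central character and the parity of $n$ so that they remain thick. Fix a good prime $p_0$, and form $R$ and $M$ for $p_0$. The Hecke operators away from $p_0$ and the level act $R$-linearly on $M$. By Lemma \ref{points} they generate a finite commutative $R$-algebra $\mathbb T$, which is Noetherian. Each form gives a point of $\operatorname{Spec}\mathbb T$. For a good prime $p=v\bar v\ne p_0$, the quantities $\Delta_v$ and $\Delta_{\bar v}$ are given by elements of $\mathbb T$.

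Choose a closed subset $Y\subset\operatorname{Spec}\mathbb T$ which is minimal among those containing a thick set $\Sigma$ of genuine forms. By Proposition \ref{surface}, for each good $p\ne p_0$ a relation $\Delta_v=r_p^2\Delta_{\bar v}$ holds on a thick subset of $\Sigma$. By minimality it holds on $Y$, and hence for every form in $\Sigma$.

Take $\pi,\pi'\in\Sigma$ of different weights. Their adjoint lifts to $\GL(3)$ are cuspidal and self-dual \cite{GJ}. Let $a_v,a_v'$ be the traces of their Satake parameters. These are real and bounded, by the Ramanujan conjecture for Bianchi forms \cite{BCGNT}. With $b=p+1+p^{-1}$ we have $\Delta_v(\pi)=p(b-a_v)$. Eliminating $r_p$ gives $(b-a_v)(b-a'_{\bar v})=(b-a'_v)(b-a_{\bar v})$. Hence
\[
a_v-a_{\bar v}-a_v'+a'_{\bar v}=O(1/p).
\]
Multiply by $a_vp^{-s}$, sum over the primes $v$ of degree one, and let $s\to1^+$. The right side stays bounded.

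By Rankin--Selberg theory \cite{JS,Sh}, such a sum for two cuspidal representations is $\log\frac1{s-1}+O(1)$ if they are isomorphic, and is bounded otherwise. The first term on the left is thus unbounded. The last two are bounded, since $\Ad\pi'$ and its conjugate differ from $\Ad\pi$ at infinity. So the second term is unbounded, and $\Ad\pi^c\simeq\Ad\pi$, where $c$ is the non-trivial automorphism of $K$.

By \cite[Theorem 4.1.2]{Ra}, $\pi^c$ is a twist of $\pi$. By \cite[Theorem 2]{LR}, such a representation is either a twist of a base change or automorphically induced. This contradicts the genuineness of $\pi$. Hence the genuine forms are not thick, which is the first assertion. The second follows from it and from the bound $g(n)=O(n)$ of \cite[Theorem 1.2]{Fu}. \qed

\medskip
{\em Proof of Theorem \ref{formula}.} By \cite[\S4.3]{FGT}, the dimension of $H^1_{\rm bc}$ is the stated main term plus $O(1)$. The CM classes and the Eisenstein classes contribute $O(1)$ \cite[\S\S4.2, 6.1]{FGT}. The remaining classes contribute $O(g(n))$ for a suitable level $\cK$ \cite[\S4.1]{FGT}. Both assertions now follow from Theorem \ref{main}. \qed

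\end{document}
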